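\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Edge Preserving Embeddings of Curve Graphs into Genus Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the curve graph of any compact, connected, orientable surface $R$ of complexity at least two has an injective, edge preserving, quasi-isometric embedding into the curve graph of every surface of sufficiently large complexity. The target may have genus zero, whatever the genus of $R$ is. The same holds for every hyperbolic graph of bounded degree. We also characterize the graphs that embed quasi-isometrically into a curve graph.
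\end{abstract}

{\small Key words: Curve graphs, edge preserving maps, quasi-isometric embeddings

MSC: 57K20, 20F65}

\section{Introduction}

All surfaces in this paper are compact, connected and orientable. If $R$ has genus $g$ and $n$ boundary components, its complexity is $\xi(R)=3g-3+n$. We write $Mod_R$ for its mapping class group. The \textit{curve graph} $\C(R)$ has a vertex for each isotopy class of essential, nonperipheral simple closed curves, and an edge for each pair of distinct classes with disjoint representatives. A map between graphs is \textit{edge preserving} if it takes adjacent vertices to adjacent vertices. Our main theorem says that the curve graphs of genus zero contain undistorted copies of all the others.

\begin{theorem}\label{A}
Let $\xi(R)\geq 2$. For every surface $\Sigma$ of sufficiently large complexity there is an injective edge preserving map $\lambda:\C(R)\to\C(\Sigma)$ which is a quasi-isometric embedding. If $\Sigma$ has genus zero, then $\lambda$ can be chosen so that, for some $\epsilon>0$ and all vertices $a,b$,
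$$|d(\lambda(a),\lambda(b))-\epsilon\, d(a,b)|\leq 8.$$
\end{theorem}

Most theorems about maps of curve graphs assert rigidity. Apart from a few small surfaces, automorphisms of $\C(R)$ come from homeomorphisms, by work of Ivanov \cite{Iv1}, Korkmaz \cite{Ko} and Luo \cite{Lu}. This was extended to superinjective maps by Irmak \cite{Ir1}, Behrstock-Margalit \cite{BMa} and Bell-Margalit \cite{BeM}, and to locally injective maps by Shackleton \cite{Sh}. Hern\'andez Hern\'andez \cite{H1}, \cite{H2} and Irmak \cite{Ir2}, \cite{Ir3} extended it to edge preserving maps. In particular, Irmak showed in \cite{Ir3} that every edge preserving self-map of the curve graph of a sphere with at least five holes comes from a homeomorphism. In all these results the complexity of the target is at most that of the domain.

Less is known about larger targets. Curve graphs have finite chromatic number \cite{BBF1}, \cite{GGV}, so they have edge preserving maps into large complete graphs. These maps have bounded image, as do the maps induced by inclusions of proper subsurfaces. Rafi-Schleimer constructed quasi-isometric embeddings from orbifold covers and from puncturing a closed surface, and asked for a classification of all quasi-isometric embeddings between curve graphs \cite[Problem 1.1]{RS}. Neither construction lowers the genus. To our knowledge, the only known quasi-isometric embeddings that do so use the exceptional isomorphisms of \cite{Lu} in genus one and two. Theorem \ref{A} shows that the topology of the target is no obstruction once its complexity is large, even for maps that are also injective and edge preserving.

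Leininger-Schleimer \cite{LS} embedded each real hyperbolic space quasi-isometrically into the curve graph of a surface built by iterated branched covers. Our method gives such embeddings for all large surfaces, including spheres with holes.

\begin{theorem}\label{B}
Theorem \ref{A} holds with $\C(R)$ replaced by any connected Gromov hyperbolic graph of bounded degree.
\end{theorem}

Both theorems come from one criterion. A \textit{coding} of a hyperbolic graph, defined in Section 2, records the branching of geodesics by words in a finite alphabet.

\begin{theorem}\label{C}
For a connected graph $X$ the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ embeds quasi-isometrically into $\C(R)$ for some $R$ with $\xi(R)\geq2$.
\item[(ii)] $X$ embeds quasi-isometrically into $\C(\Sigma)$ whenever $\xi(\Sigma)$ is large enough.
\item[(iii)] $X$ is hyperbolic, has finite asymptotic dimension, and has a coding.
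\end{enumerate}
\end{theorem}

In Section 2 we show that $\C(R)$ has a coding, although it is locally infinite. We use ideas from the quasi-tree constructions of Bestvina-Bromberg-Fujiwara \cite{BBF1}, \cite{BBF2} and from the binary trees of Buyalo-Dranishnikov-Schroeder \cite{BDS}, and we use separability in the manner of Haglund-Wise \cite{HaW}. In Section 3 we send the geodesics issuing from a base vertex to geodesics made of boundaries of punctured disks, and we write the words of the coding as braids inside these disks. The connectivity theorems of Gabai \cite{Ga} and Skipper-Wu \cite{SW} allow us to do this for all geodesics at once. Wright \cite{Wr} used a related procedure to push paths away from a base vertex. In Section 4 we pass to targets of arbitrary genus.

Theorem \ref{A} cannot be improved to give maps that also preserve nonadjacency, and so it cannot give isometric embeddings. Indeed, by plumbing annuli one sees that every finite graph is the intersection graph of a family of curves on any surface of large genus. But $K_5$ with each edge subdivided once is not an intersection graph of curves in the plane \cite{EET}. We do not estimate how large $\xi(\Sigma)$ has to be in terms of $R$.

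\section{Codings of $\C(R)$ when $\xi(R)\geq 2$}

Throughout this section $\xi(R)\geq 2$. We begin with the definition of a coding.

Let $X$ be a connected hyperbolic graph with a base vertex $o$. Put $|a|=d(o,a)$ and $(a|b)=\frac12(|a|+|b|-d(a,b))$. The finite words in an alphabet form a tree, in which each word is adjacent to its extensions by one letter. A \textit{coding} of $X$ consists of integers $m,\kappa\geq1$, a finite alphabet, and, for every set $Q$ of vertices, maps $w^1_Q,\dots,w^m_Q$ from the vertices of $X$ to words, with the following properties.
\begin{enumerate}
\item[(C1)] If some geodesic from $o$ to $a$ misses the $\kappa$-neighborhood of $Q$, then every $w^i_Q(a)$ is empty.
\item[(C2)] If some geodesic from $a$ to $b$ misses the $\kappa$-neighborhood of $Q$, then $d(w^i_Q(a),w^i_Q(b))\leq1$ for every $i$.
\item[(C3)] Suppose $|a|,|b|\geq(a|b)+\kappa$. If $Q$ contains the vertex at distance $\lfloor(a|b)\rfloor$ from $o$ on some geodesic from $o$ to $a$, then $d(w^i_Q(a),w^i_Q(b))\geq5$ for some $i$.
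\end{enumerate}

A \textit{domain} is an isotopy class of essential connected subsurfaces other than pairs of pants. We allow $R$ itself and nonperipheral annuli. Two domains are equal, disjoint, nested or transverse. Let $\M$ be the marking graph of \cite{MM2}. It is connected and locally finite, and $Mod_R$ acts on it cocompactly. If $x$ is a marking, or a multicurve that cuts a domain $W$, we let $\pi_W(x)$ be a vertex in its projection to $\C(W)$. We write $d_W(x,y)$ for the distance between such vertices and $[x,y]_W$ for a geodesic joining them. The graph $\C(W)$ of an annulus is identified with $\mathbb Z$, at the cost of a bounded additive error. There is a constant $M=M(R)$ for which the following standard facts hold.
\begin{enumerate}
\item[(P1)] Each $\C(W)$ is $M$-hyperbolic. Multicurves, markings and pairs of adjacent markings have projections of diameter at most $M$ \cite{MM1}, \cite{MM2}.
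\item[(P2)] If $V\subsetneq W$ and all vertices of a geodesic in $\C(W)$ cut $V$, then its projection to $\C(V)$ has diameter at most $M$ \cite{MM2}.
\item[(P3)] If $V,W$ are transverse and $x$ cuts both, then $d_V(x,\partial W)\leq M$ or $d_W(x,\partial V)\leq M$ \cite{Be}.
\item[(P4)] If $x,y\in\M$, $d_W(x,y)>M$ and $\partial W$ cuts $U$, then $\pi_U(\partial W)$ is within $M$ of $[x,y]_U$. This follows from (P2) and (P3) after enlarging $M$.
\item[(P5)] For $x,y\in\M$, only finitely many $W$ have $d_W(x,y)>M$, and a bound on all the $d_W(x,y)$ gives a bound on $d_\M(x,y)$ \cite{MM2}. For a multicurve $c$, a bound on $d_W(c,y)$ for all $W$ cut by $c$ gives a bound on the distance from $y$ to the markings whose base contains $c$ \cite{BKMM}.
\item[(P6)] Any $x,y\in\M$ are joined by a \textit{hierarchy path}, whose projection to each $\C(W)$ stays within $M$ of $[x,y]_W$ \cite{MM2}, \cite{BHS}. Any three markings have a \textit{centroid}, a marking whose projection to each $\C(W)$ is within $M$ of all three sides of the corresponding triangle \cite{BMi}.
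\end{enumerate}

In this section $O(1)$ denotes a quantity bounded in terms of $R$ only. We fix integers $\theta_0$, $\theta$ and $K\geq20\theta$, each large enough in terms of $R$ and the preceding ones. For each curve $a$ we fix a marking $\mu(a)$ whose base contains $a$, and we put $\mu_0=\mu(o)$ for a base vertex $o$ of $\C(R)$.

An \textit{arm} is a triple $e=(W,p,q)$, where $W$ is a domain and $p,q$ are vertices of $\C(W)$. Its \textit{reverse} is $\bar e=(W,q,p)$. We define
$$b_e(x)=d_W(p,x)-d_W(q,x),\qquad h_e(x)=(b_e(x)-b_e(\mu_0))_+,$$
where $s_+=\max(s,0)$. Up to an additive constant and an error $O(1)$, $b_e(x)$ is twice the position along $[p,q]$ of the point closest to $\pi_W(x)$. So $b_e$ and $h_e$ are monotone along geodesics of $\C(W)$, up to $O(1)$. We have $h_e(\mu_0)=0$, and $d_W(x,y)\leq M$ implies $|h_e(x)-h_e(y)|\leq\theta$. Let $B_e=\{x\in\M: h_e(x)>\theta\}$. Two arms $e,f$ are \textit{compatible} if $h_e$ varies by at most $\theta$ on $B_f$, or $h_f$ varies by at most $\theta$ on $B_e$.

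\begin{lemma}\label{words}
Let $\E$ be a set of pairwise compatible arms, each labeled by a letter $\alpha_e\in\{\mathsf s,\mathsf t\}$. There is a map $w$ from $\M$ to words in $\mathsf s,\mathsf t$ with the following properties.
\begin{enumerate}
\item[(i)] If $h_e(x)\leq\theta$ for all $e\in\E$, then $w(x)$ is empty.
\item[(ii)] If $|h_e(x)-h_e(y)|\leq\theta$ for all $e\in\E$, then one of $w(x),w(y)$ extends the other by at most $2\theta$ letters.
\item[(iii)] Let $e,f\in\E$ have different letters, and let $y,z,\mu,\mu'\in\M$. Suppose that $h_e(y)=h_f(z)=0$, that $h_e(z),h_e(\mu),h_f(y),h_f(\mu')\geq K$, and that $|h_{e'}(y)-h_{e'}(z)|\leq\theta$ for all other $e'\in\E$. Then $w(\mu)$ and $w(\mu')$ each have at least $K-9\theta$ letters beyond their longest common prefix.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_e=\{h_e\geq5\theta\}$. We discard the arms for which $A_e$ is empty, and we put $|e|=d_\M(\mu_0,B_e)$. We first observe:

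\smallskip
$(*)$ \textit{If $e\neq f$, $|e|\leq|f|$, and $h_e,h_f\geq4\theta$ at some marking, then $|e|<|f|$ and $h_e$ varies by at most $\theta$ on $B_f$.}
\smallskip

\noindent If $h_f$ varied by at most $\theta$ on $B_e$, then $B_f$ would contain the $1$-neighborhood of $B_e$, which gives $|f|<|e|$. So the other case of compatibility holds, and it gives $|e|<|f|$ in the same way.

Next let $\mathcal F\subset\E$ be finite, and suppose that the sets $A_f$, $f\in\mathcal F$, have connected intersection graph. We claim that their union lies in $\{h_e\geq4\theta\}$, where $e\in\mathcal F$ minimizes $|e|$. By induction, the union over each component of $\mathcal F\setminus\{e\}$ lies in some $\{h_f\geq4\theta\}$ with $f\in\mathcal F\setminus\{e\}$. This set meets $A_e$, so $h_e\geq4\theta$ on $B_f$ by $(*)$. This proves the claim.

Let $\sim_e$ be the equivalence relation generated by declaring two markings equivalent when they lie in a common $A_f$ with $|f|>|e|$. By the claim and $(*)$, if $x\sim_ey$ and $h_e(y)\geq4\theta$, then $|h_e(x)-h_e(y)|\leq\theta$. Hence $n_e(x)=\max_{y\sim_ex}(h_e(y)-7\theta)_+$ satisfies
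$$(h_e-7\theta)_+\leq n_e\leq(h_e-6\theta)_+ .$$
By definition, $n_e$ is constant on $A_f$ whenever $|e|<|f|$. Let $w(x)$ be the product of the words $\alpha_e^{n_e(x)}$ in increasing order of $|e|$. The arms with $n_e(x)>0$ have distinct values of $|e|$ by $(*)$, all at most $d_\M(\mu_0,x)$. So $w(x)$ is a well defined finite word, and (i) is clear.

In (ii), every arm $e$ that contributes to $w(x)$ or $w(y)$ has $x,y\in A_e$. So the two words have the same exponents, except for the last such arm. Its exponents differ by at most $2\theta$.

In (iii), every $e'\neq e,f$ that contributes to $w(y)$ or $w(z)$ has $y,z\in A_{e'}$. Both $h_e$ and $h_f$ then vary by at least $K$ on $B_{e'}$, so $|e'|<|e|,|f|$ by $(*)$. Therefore $w(z)=u\alpha_e^{n_e(z)}$ and $w(y)=u'\alpha_f^{n_f(y)}$. As in (ii), the lengths of $u$ and $u'$ differ by at most $2\theta$. Since $z,\mu\in A_e$, the word $w(\mu)$ begins with $u\alpha_e^{K-7\theta}$. Similarly $w(\mu')$ begins with $u'\alpha_f^{K-7\theta}$. This proves (iii).
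\end{proof}

Two arms $e=(W,p,q)$ and $f=(W,p',q')$ with the same domain \textit{overlap} if $|b_e(p')-b_e(q')|>\theta_0$. This relation is symmetric, and it is unchanged by reversing an arm. In a tree the left side is twice the length of $[p,q]\cap[p',q']$. For $V\subsetneq W$, we say that $e=(W,p,q)$ is \textit{clear of} $V$ if $h_e(\partial V)\leq\theta_0$, or if there are markings $y,z$ with $\pi_W(y)=p$, $\pi_W(z)=q$ and $d_V(y,z)\leq M$.

\begin{lemma}\label{compatible}
Arms $e=(W,p,q)$ and $f=(V,p',q')$ are compatible in each of these cases:
\begin{enumerate}
\item[(i)] $V$ and $W$ are transverse;
\item[(ii)] $V=W$, and either $f=\bar e$ or the arms do not overlap;
\item[(iii)] $V\subsetneq W$ and $e$ is clear of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
In cases (i) and (ii) there are numbers $s,s'$ such that every marking $x$ has $|h_e(x)-s|\leq\theta/2$ or $|h_f(x)-s'|\leq\theta/2$. In (i) this is (P3). If $f=\bar e$, then one of $h_e(x),h_f(x)$ is zero. If the arms do not overlap, we approximate $p,q,p',q',\pi_W(x)$ by a tree, and find that $|b_e(x)-b_e(p')|$ or $|b_f(x)-b_f(p)|$ is at most $\theta_0+O(1)$. Now take $x=\mu_0$. By symmetry we may assume $|s'|\leq\theta/2$. Then $|h_e-s|\leq\theta/2$ on $B_f$, as required.

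In (iii), suppose first that $h_e(\partial V)\leq\theta_0$. For $x,x'\in B_e$ we have $h_e\geq\theta-O(1)$ along $[x,x']_W$. So this geodesic is far from $\partial V$, and $d_V(x,x')\leq M$ by (P4). Thus $h_f$ varies by at most $\theta$ on $B_e$.

Suppose instead that $h_e(\partial V)>\theta_0$, and take $y,z$ as in the definition. Along $[\mu_0,y]_W$ we have $h_e=O(1)$, so $d_V(\mu_0,y)\leq M$ by (P4). If $x\in B_f$, then $d_V(\mu_0,x)>\theta/2$, so $d_V(x,y)$ and $d_V(x,z)$ exceed $M$. By (P4), $\partial V$ is within $M$ of both $[x,y]_W$ and $[x,z]_W$. Hence $b_e(x)=b_e(\partial V)+O(1)$, and $h_e$ varies by at most $\theta$ on $B_f$.
\end{proof}

The next lemma shows that the branching of two paths is always detected inside a ball of bounded radius in $\M$.

\begin{lemma}\label{branch}
There is a constant $T$ with the following property. Let $\nu$ be a centroid of $\mu_0,\mu,\mu'$, and suppose that $d_R(\nu,\mu),d_R(\nu,\mu')\geq K$. Then there are markings $y,z$ with $d_\M(y,z)\leq T$ and $d_R(\nu,y)\leq K+M$, and domains $W,W'$ which are not disjoint, such that the arms
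$$e=(W,\pi_W(y),\pi_W(z)),\qquad f=(W',\pi_{W'}(z),\pi_{W'}(y))$$
satisfy $h_e(\mu)\geq K$ and $h_f(\mu')\geq K$. If $W'\subsetneq W$ then $e$ is clear of $W'$, and if $W\subsetneq W'$ then $f$ is clear of $W$.
\end{lemma}

\begin{proof}
On a hierarchy path from $\nu$ to $\mu$, let $x$ be the first marking such that $d_W(\nu,x)\geq K$ for some domain $W$. On a hierarchy path from $\nu$ to $\mu'$, let $y$ be the first marking such that $d_{W'}(\nu,y)\geq K$ for some domain $W'$ not disjoint from $W$. Both exist, because the domain $R$ is allowed. We have $d_U(\nu,x)\leq K+M$ for all $U$, and $d_U(\nu,y)\leq K+M$ for all $U$ not disjoint from $W$.

Let $c$ be the core of $W$ if $W$ is an annulus, and the multicurve $\partial W\cup\pi_W(x)$ otherwise. By (P5) there are finitely many possibilities for $(\nu,x,W,c)$ up to $Mod_R$. So $d_U(c,x)$ is bounded in terms of $K$, for every $U$ cut by $c$. Such a $U$ is not disjoint from $W$, so $d_U(c,y)$ is bounded too. By (P5) there is a marking $z$, at bounded distance from $y$, whose base contains $c$. If $W$ is an annulus we apply a bounded power of its Dehn twist to $z$. In either case we get $d_W(x,z)=O(1)$ and $d_\M(y,z)\leq T$, where $T$ depends only on $K$ and $R$.

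For $U=W$ and for $U=W'$, the vertex $\pi_U(y)$ is within $M$ of $[\nu,\mu']_U$. We claim that $\pi_U(z)$ is within $O(1)$ of $[\nu,\mu]_U$. For $U=W$ this holds by construction. If $\partial W$ cuts $W'$, it follows from (P4), because $z$ contains $\partial W$. If $W'\subsetneq W$, then $\partial W'$ is within $M$ of $[\nu,\mu']_W$ by (P4). So it is at distance at least $K-O(1)$ from $[z,\mu]_W$, and $d_{W'}(z,\mu)\leq M$. This proves the claim.

Approximating the triangle $\mu_0,\mu,\mu'$ in $\C(W)$ by a tripod, we now get $h_e(\mu)=2d_W(\nu,z)+O(1)\geq K$, and $h_e=O(1)$ along $[\nu,\mu']_W$. If $W'\subsetneq W$, the latter gives $h_e(\partial W')\leq\theta_0$. The argument for $f$ is symmetric.
\end{proof}

Call an arm \textit{short} if it has the form $(W,\pi_W(y),\pi_W(z))$ with $d_\M(y,z)\leq T$ and $d_W(y,z)\geq K/2$. The arms in Lemma \ref{branch} are short.

\begin{lemma}\label{color}
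The short arms can be colored with finitely many colors so that distinct overlapping arms have different colors.
\end{lemma}

\begin{proof}
It is enough to bound the number of short arms that overlap a given short arm $e$, with domain $W$. If $W$ is an annulus, these are intervals of $\mathbb Z$ of bounded length that meet a given one, and the bound is clear.

Otherwise we use Bowditch's theorem that $Mod_W$ acts acylindrically on $\C(W)$ \cite{Bo}: for each $r$ there are $r',r''$ such that at most $r''$ elements move each of two vertices at distance at least $r'$ by at most $r$. By (P5), the short arms with nonannular domain lie in finitely many $Mod_R$-orbits. So those with domain $W$ lie in boundedly many $Mod_W$-orbits, and their lengths are bounded. Fix a representative $e'$ of one orbit, and fix geodesics for $e$ and $e'$. If $\gamma e'$ overlaps $e$, then $\gamma$ takes two vertices of the geodesic of $e'$, at distance at least $\theta_0/2-O(1)$, to within $O(1)$ of two vertices of the geodesic of $e$. There are boundedly many choices for these four vertices. Since $\theta_0$ is large, each choice allows boundedly many $\gamma$.
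\end{proof}

\begin{lemma}\label{group}
There is a finite index normal subgroup $\Gamma$ of $Mod_R$ such that adjacent vertices of $\C(R)$ lie in different $\Gamma$-orbits, and such that the following hold whenever $d_\M(y,z)\leq T$ and $d_V(y,z),d_{V'}(y,z)>M$.
\begin{enumerate}
\item[(i)] If $V,V'$ are not disjoint, then no member of $\Gamma V$ is disjoint from a member of $\Gamma V'$.
\item[(ii)] If $V\neq V'$, then $\Gamma V\neq\Gamma V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a,b$ be curves with $i(a,b)>0$. There is a finite cover of $R$ in which they have elevations meeting exactly once. To see this, take two crossing axes, and apply Scott's theorem \cite{Sc} to the Schottky group generated by high powers of the corresponding elements. The mapping classes that have a lift acting trivially on the mod $2$ homology of this cover form a subgroup of finite index. Every $\gamma$ in its normal core satisfies $i(\gamma a,b)>0$.

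If $a\neq a'$, there is a curve $b$ with $i(a,b)>0=i(a',b)$. So $a$ and $a'$ lie in different orbits of some finite index normal subgroup.

There are finitely many $Mod_R$-orbits of edges of $\C(R)$, and by (P5) finitely many orbits of pairs $(V,V')$. So it is enough to treat each of them separately and intersect the subgroups. We have just treated the edges. This also gives (i) when $V=V'$ is an annulus. In the other cases of (i), the domains $V$ and $V'$ contain intersecting curves, and the first paragraph applies. For (ii), we arrange that distinct curves in $\partial V\cup\partial V'$ lie in different orbits, and that $\Gamma$ acts trivially on mod $3$ homology. If $\gamma V=V'$, then $\gamma$ fixes every curve of $\partial V$. It therefore fixes every complementary component of $\partial V$ \cite{Iv2}, and $V=V'$.
\end{proof}

\begin{theorem}\label{coding}
The graph $\C(R)$ has a coding.
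\end{theorem}

\begin{proof}
To each outcome $y,z,W,W',e,f$ of Lemma \ref{branch} we attach a labeled set $\E$ of short arms. It contains the short arms with domain in $\Gamma W$ and with the color of $e$, labeled $\mathsf s$. If $W=W'$, we add their reverses, labeled $\mathsf t$. If $W\neq W'$, we add the short arms with domain in $\Gamma W'$ and with the color of $f$, labeled $\mathsf t$. In this second case we then discard every arm that fails to be clear of some member of $\Gamma W\cup\Gamma W'$ properly nested in its domain. Only finitely many labeled sets $\E^1,\dots,\E^m$ arise in this way. By Lemmas \ref{compatible}, \ref{color} and \ref{group}, each consists of pairwise compatible arms.

We check that $\E$ satisfies the hypotheses of Lemma \ref{words}(iii). By Lemma \ref{group}(ii), we have $d_V(y,z)\leq M$ for all $V\in\Gamma W\cup\Gamma W'$ other than $W,W'$. Together with Lemma \ref{branch}, this shows that $e$ and $f$ are not discarded. It also gives $|h_{e'}(y)-h_{e'}(z)|\leq\theta$ for the arms $e'$ with such a domain $V$. Any other $e'\in\E\setminus\{e,f\}$ has the same domain as $e$ or $f$ and does not overlap that arm, so it satisfies the same inequality. Finally, $b_e$ attains its minimum at $y$ and its maximum at $z$. Hence $h_e(y)=0$ and $h_e(z)\geq h_e(\mu)\geq K$, and similarly for $f$.

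Let the \textit{position} of an arm $(V,p,q)$ be a curve of $\partial V$ if $V\neq R$, and $p$ if $V=R$. Suppose that $|a|,|b|\geq(a|b)+\kappa$ with $\kappa$ large. Then Lemma \ref{branch} applies to $\mu(a),\mu(b)$. By (P4), the positions of the resulting $e,f$ are within a constant $T'$ of the vertex mentioned in (C3).

Given $Q$, apply Lemma \ref{words} to the arms of $\E^i$ whose position is within $T'$ of $Q$. Cut the word $w(\mu(a))$ into consecutive subwords of length $2\theta$, and drop the remainder. The result $w^i_Q(a)$ is a word in the finite alphabet $\{\mathsf s,\mathsf t\}^{2\theta}$. Property (C3) follows from Lemma \ref{words}(iii), as $K\geq20\theta$.

If $\kappa$ is large and a geodesic from $a$ to $b$ misses the $\kappa$-neighborhood of $Q$, then $|h_{e'}(\mu(a))-h_{e'}(\mu(b))|\leq\theta$ for all the arms $e'$ that we used. For proper domains this follows from (P4). For the domain $R$ it follows from hyperbolicity, since short arms have bounded length. So (C1) and (C2) follow from Lemma \ref{words}(i) and (ii).
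\end{proof}

\begin{lemma}\label{bounded}
A connected hyperbolic graph $X$ of bounded degree has a coding.
\end{lemma}

\begin{proof}
Repeat the argument with a single domain $W$, and with $X$ in the roles of both $\M$ and $\C(W)$. In Lemma \ref{branch}, take $z$ and $y$ at distance $\lfloor(a|b)\rfloor+K$ from $o$ on geodesics to $a$ and $b$. Lemma \ref{color} holds because overlapping short arms lie at bounded distance from each other. Lemma \ref{group} is not needed.
\end{proof}

\section{Edge Preserving Maps into $\C(\Sigma)$ when $\Sigma$ has genus zero}

Throughout this section $X$ is a connected hyperbolic graph of asymptotic dimension at most $k$, with a coding. Adding constant empty words to the coding, we may increase $m$ at will, and we take $m\geq2$. We fix
$$N\geq12m(3k+2),$$
and we let $\Sigma$ be the sphere with $N+1$ holes. We view $\Sigma$ as the plane with punctures labeled $1,\dots,N$. From now on $M=M(\Sigma)$.

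A point of a simplicial complex is written as a function from the vertices to $[0,1]$ whose maximum is $1$ and whose support is a simplex. We measure distances between such points in the supremum norm, except where we mention the path metric of a tree.

We first describe the spaces that we use. Let $\FM(n)$ be the Fulton-MacPherson compactification of the space of $n$ distinct labeled points in the plane, modulo translations and positive dilations; see \cite{LV}. It is a compact semialgebraic manifold with corners. Its fundamental group is the pure braid group $P_n$, and its universal cover $E_n$ is contractible. The interior of $E_n$ is an $\mathbb R$-bundle over the Teichm\"uller space of the $n$-punctured plane. As in Harvey's bordification \cite{Har}, the closed faces of codimension one correspond to curves, and faces meet exactly when their curves are disjoint. The face of a curve around $p$ punctures is a product $E_p\times E_{n-p+1}$. Its first factor records the shape of an infinitesimal cluster of $p$ points.

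Put $E=E_N$, and fix an interior point $*$ of $E_{3m}$. A \textit{block} $Y$ is an isotopy class of disks in $\Sigma$ containing $3m$ punctures, together with an identification of the first factor of the face of $\partial Y$ with $E_{3m}$. The identification must cover the identity of $\FM(3m)$, where the punctures are ordered by their labels. We also require all these labels to have the same parity, which we call the \textit{parity} of $Y$. Let $E_Y$ be the subset $\{*\}\times E_{N-3m+1}$ of the face.

A \textit{simplex of blocks} is a set $\sigma$ of blocks with pairwise disjoint disks. Let $Z_\sigma$ be the complement of these disks, and let $n=N-|\sigma|(3m-1)$. The faces of the blocks of $\sigma$ meet in $(E_{3m})^\sigma\times E_n$. So
$$E_\sigma=\bigcap_{Y\in\sigma}E_Y$$
is a copy of $E_n$, on which the stabilizer of $\sigma$ acts as $P_n$. Blocks that do not form a simplex have no common point in their sets $E_Y$. We triangulate $E$ equivariantly so that all faces and all $E_Y$ are subcomplexes, and we write $E^{(l)}$ for the $l$-skeleton.

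Assign a marking of $\Sigma$ to each open simplex of $E$, equivariantly. This defines $\pi_W(x)$ for $x\in E$. By cocompactness there is a constant $C_0$ with two properties, for all domains $W$. First, $d_W(x,x')\leq C_0$ if $x,x'$ lie in one closed simplex. Second, $d_W(x,c)\leq C_0$ if $x$ lies on the face of a curve $c$ that cuts $W$.

\begin{lemma}\label{far}
Let $\sigma$ be a simplex of at most $k+1$ blocks, and let $D>0$. There is a cellular homotopy $H:E_\sigma^{(2k)}\times[0,1]\to E_\sigma$, equivariant for the stabilizer of $\sigma$, such that $H(x,0)=x$ and $d_{Z_\sigma}(x,H(x,1))\geq D$ for all $x$.
\end{lemma}

\begin{proof}
Write $Z=Z_\sigma$. It is a sphere with $n+1$ holes, and $n\geq2k+4$. The Gromov boundary of $\C(Z)$ is the space of ending laminations \cite{Kl}, which is $(n-4)$-connected by Gabai's theorem \cite{Ga}. Since $P_n$ acts freely on $E_\sigma$, there is an equivariant continuous map $\eta:E_\sigma^{(2k)}\to\partial\C(Z)$.

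Let $D'$ be large. In the rest of the proof, ``bounded'' means bounded independently of $D'$. By cocompactness, $E_\sigma^{(2k)}$ has an iterated barycentric subdivision such that, for adjacent vertices $u,u'$, the Gromov product of $\eta(u)$ and $\eta(u')$ at $\pi_Z(u)$ is at least $D'$. For each vertex $u$ choose, equivariantly, a curve $c_u$ at distance $D'$ from $\pi_Z(u)$, up to bounded error, on a uniform quasigeodesic ray toward $\eta(u)$. Choose also, equivariantly, a point of the Teichm\"uller space of $Z$ at which $c_u$ is shortest. By hyperbolicity, $d(c_u,c_{u'})$ is bounded for adjacent vertices.

Extend this map over the simplices by iterated coning along Teichm\"uller geodesics, using the barycentric order on vertices. The shortest curves along a Teichm\"uller geodesic form a uniform unparametrized quasigeodesic \cite{MM1}. So over a simplex with a vertex $u$, the shortest curves stay at bounded distance from $c_u$.

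The interior of $E_\sigma$ is an $\mathbb R$-bundle over Teichm\"uller space, so our map lifts equivariantly to it. On this interior, $\pi_Z$ is at bounded distance from the shortest curve. Indeed, both are coarsely equivariant, and both are locally bounded on $E_\sigma$, because a curve is short near its face. After simplicial approximation we obtain an equivariant cellular map $E_\sigma^{(2k)}\to E_\sigma$ that moves $\pi_Z$ by at least $D'$ minus a bounded amount. As $E_\sigma$ is contractible, this map is joined to the inclusion by an equivariant cellular homotopy.
\end{proof}

Let $\St_l$ be the space of pairs $(x,t)$ as follows. The point $t$ lies in the complex of blocks, its support consists of at most $k+1$ blocks of one parity, and $x\in E^{(l)}\cap E_{\supp t}$. This is a locally finite complex of dimension at most $l+k$, on which $P_N$ acts freely and cocompactly.

\begin{lemma}\label{next}
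There is an equivariant continuous map $(x,t)\mapsto(x',t')$ on $\St_{2k+1}$ such that the blocks in $\supp t'$ have parity opposite to those in $\supp t$, and $x'\in E_Y$ whenever $t'(Y)>0$ or $t(Y)\geq1/3$.
\end{lemma}

\begin{proof}
For a simplex $\sigma$ of blocks of one parity, let $\mathcal L_\sigma$ be the complex of blocks of the other parity that are disjoint from $\sigma$. Skipper-Wu \cite{SW} proved that, on a connected surface with $p$ marked points, the complex of disjoint disks containing $q\geq2$ marked points each is $(\lfloor\frac{p+1}{2q-1}\rfloor-2)$-connected. Its links are complexes of the same kind, so it is weakly Cohen-Macaulay of dimension $\lfloor\frac{p+1}{2q-1}\rfloor-1$. The complex $\mathcal L_\sigma$ is a complete join over such a complex, with $q=3m$ and $p\geq\lfloor N/2\rfloor$. It is therefore weakly Cohen-Macaulay of the same dimension \cite[Proposition 3.5]{HW}. By our choice of $N$, it is $3k$-connected.

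Let $\mathcal N_\sigma=\{(x',t'):t'\in\mathcal L_\sigma,\ x'\in E_{\sigma\cup\supp t'}\}$. The spaces $E_{\sigma\cup\supp t'}$ are contractible, so the projection $\mathcal N_\sigma\to\mathcal L_\sigma$ is a homotopy equivalence. Also $\mathcal N_\tau\subset\mathcal N_\sigma$ when $\sigma\subset\tau$.

Triangulate $\St_{2k+1}$ equivariantly so that the sets $\{t(Y)\geq1/3\}$ are subcomplexes. For a cell $c$, let $\sigma(c)$ be the set of blocks with $t(Y)\geq1/3$ on $c$. By induction on dimension, one orbit at a time, we map $c$ into $\mathcal N_{\sigma(c)}$. This is possible because the boundary of $c$ is already mapped there and $\dim c\leq3k+1$.
\end{proof}

A curve that does not cut $Z_\tau$ is isotopic into a disk of $\tau$. Hence, if the blocks of $\tau$ have one parity, every curve in a block of the other parity cuts $Z_\tau$, and so does the boundary of that block. We will use this remark repeatedly.

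\begin{lemma}\label{step}
There is an equivariant, uniformly continuous map $\Theta:(x,t)\mapsto(x',t')$ on $\St_k$ with the following properties.
\begin{enumerate}
\item[(i)] The blocks in $\supp t'$ have parity opposite to those in $\supp t$, and $x'\in E_Y$ whenever $t'(Y)>0$ or $t(Y)\geq1/2$.
\item[(ii)] There is a simplex $\tau$, with $\{Y:t(Y)\geq1/2\}\subset\tau\subset\supp t$, such that $d_{Z_\tau}(x,\partial Y')\geq C_0+10M$ for all $Y'\in\supp t'$.
\item[(iii)] There is a constant $C_1$, independent of $(x,t)$, such that $d_W(x,\partial Y')\leq C_1$ for all $Y'\in\supp t'$ and all $W$ cut by $\partial Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Uniform continuity and (iii) follow from continuity, equivariance and cocompactness. For the same reason, the map of Lemma \ref{next} satisfies (iii) with some constant $B_0$.

For $s=1,\dots,k+1$ in turn, we use Lemma \ref{far} to choose homotopies $H_\sigma$ for all simplices with $|\sigma|=s$, equivariantly, with
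$$D=D_s=3C_0+10M+B_0+\dots+B_{s-1}.$$
We then let $B_s$ be a bound for $d_W(x,H_\sigma(x,u))$ over all $W$, $x$, $u$ and all $\sigma$ with $|\sigma|=s$. It exists by cocompactness.

Let $(x,t)\in\St_k$. Let $\sigma_1\supsetneq\dots\supsetneq\sigma_p$ be the sets $\{Y:t(Y)>u\}$ for $0<u<1/4$. Let $u_i$ be the length of the interval of those $u$ that give $\sigma_i$. Starting at $x$, apply $H_{\sigma_1},\dots,H_{\sigma_p}$ in this order, running $H_{\sigma_i}$ for time $\min(1,4(k+1)u_i)$. This makes sense because $E_{\sigma_i}\subset E_{\sigma_{i+1}}$, $p\leq k+1$, and each homotopy raises the dimension of the skeleton by at most one. The end point $\bar x$ depends continuously on $(x,t)$, since a simplex enters or leaves the list with running time zero. It lies in $E^{(2k+1)}\cap E_{\sigma_p}$. So $(\bar x,\bar t)\in\St_{2k+1}$, where $\bar t=(4t-1)_+/3$. We define $\Theta(x,t)$ by applying Lemma \ref{next} to $(\bar x,\bar t)$. Then (i) holds.

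Since $\sum u_i=1/4$, some $\tau=\sigma_i$ has running time $1$. Let $s=|\tau|$. The homotopy $H_\tau$ moves $\pi_{Z_\tau}$ by at least $D_s$. The later homotopies move it by at most $B_1+\dots+B_{s-1}$. If $i>1$, the earlier ones all take place in $E_Y$ for a block $Y\in\sigma_{i-1}\setminus\tau$. Since $\partial Y$ cuts $Z_\tau$, together they move $\pi_{Z_\tau}$ by at most $2C_0$. This proves (ii).
\end{proof}

We now explain how to write words inside blocks. Fix disjoint disks $V_1,\dots,V_m$, with three punctures each, in the plane with $3m$ punctures. They determine domains $V_i(Y)$ inside every block $Y$. Let $F$ be the free group on the alphabet of the coding. Embed $F$ in $P_3$ so that its orbit map to the Farey graph is a quasi-isometric embedding; a Schottky group of pseudo-Anosov elements will do. Using the disks $V_i$ we get $F^m\subset P_{3m}$. Choose an equivariant continuous map from the product of $m$ Cayley trees of $F$ to $E_{3m}$, taking the identity to $*$. Precompose it with the map that raises each generator to the power $\Lambda$, and call the result $\iota$. The tree $\mathbb T$ of words lies in the Cayley tree, so $\iota$ is defined on $\mathbb T^m$.

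For $x\in E_\sigma$ and $\ell=(\ell_Y)_{Y\in\sigma}\in(\mathbb T^m)^\sigma$, let $\ell\cdot x\in(E_{3m})^\sigma\times E_n$ be obtained from $x$ by replacing its coordinates $*$ with $\iota(\ell_Y)$. A block with \textit{trivial} $\ell_Y$, that is, with all $m$ words empty, may be left out of $\sigma$. So $\ell\cdot x$ lies on the face of $\partial Y$ whenever $x\in E_Y$, and it stays in $E_Y$ if $Y\notin\sigma$. The map $(\ell,x)\mapsto\ell\cdot x$ is uniformly continuous, uniformly in $\sigma$. This is because it extends to Cayley trees, where it is equivariant for a cocompact action, and there are finitely many orbits of $\sigma$.

The group $P_{3m}\times P_{N-3m+1}$ acts cocompactly on the face of $\partial Y$, and its second factor acts trivially on $\C(V_i(Y))$. Hence we can fix $\Lambda$ so large that the following holds.

\smallskip
$(**)$ \textit{Let $z,z'$ lie on the face of $\partial Y$, with first coordinates $\iota(\ell_Y)$ and $\iota(\ell'_Y)$. If the $i$-th components of $\ell_Y$ and $\ell'_Y$ are at distance at least $1$ in the path metric of $\mathbb T$, then $d_{V_i(Y)}(z,z')>2C_0+2C_1+3M$.}
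\smallskip

We turn to $X$. Fix a spanning tree consisting of geodesics from $o$. For $r\leq|a|$, let $a[r]$ be the vertex at distance $r$ from $o$ on the path to $a$ in this tree. Fix $\delta\geq1$ such that geodesic triangles in $X$ are $\delta$-thin. In particular $d(a[r],b[r])\leq\delta$ for $r\leq(a|b)$. Put $\rho=3\delta+2\kappa$. Since $X$ has asymptotic dimension at most $k$, its vertices can be partitioned into \textit{pieces}, of diameter at most some $\Delta$, so that each ball of radius $\rho$ meets at most $k+1$ pieces.

Let $L$ be an integer, large in terms of all the choices made so far, and put $r_j=3jL$. If a map $f$ is defined on the ball $B(a,L)$, we define its \textit{smoothing} at $a$ to be the function
$$\hat f(a):p\mapsto\bigl(1-d(a,f^{-1}(p))/L\bigr)_+ .$$
It equals $1$ at $f(a)$, it is supported in $f(B(a,L))$, and it is $1/L$-Lipschitz in $a$.

Suppose that we are given blocks $Y_j(a)$ for $|a|\geq r_j$, depending only on $a[r_j]$. For a block $Y$ put
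$$Q=Q_{j,Y}=\{b: r_j\leq|b|<r_{j+1},\ Y_j(b)=Y\}.$$
For $|a|\geq r_{j+1}+2L$, write $a^*=a[r_{j+1}+2L]$ and define
$$\ell_j(a)_Y=(\hat w^1_Q(a^*),\dots,\hat w^m_Q(a^*)).$$
Geodesics between points of $B(a^*,L)$ stay at distance at least $L-\delta$ from $Q$. So by (C2), each $w_Q^i$ maps this ball to a vertex or an edge of $\mathbb T$, and $\ell_j(a)_Y\in\mathbb T^m$. If $\ell_j(a)_Y$ is nontrivial, then by (C1) a geodesic from $o$ to some $a'\in B(a^*,L)$ passes within $\kappa$ of some $b\in Q$. Then $(a'|b)\geq r_j-\kappa$ and $(a^*|a')\geq r_j$. Hence
\begin{equation}\label{support}
Y=Y_j(b)\quad\text{for some $b$ with}\quad d(a[r_j],b[r_j])\leq2\delta+2\kappa .
\end{equation}

\begin{lemma}\label{construct}
For each $j\geq0$ there are blocks $Y_j(a)$ with the parity of $j$, defined for $|a|\geq r_j$, and points $(x_j(a),t_j(a))\in\St_k$, defined for $|a|\geq r_{j+1}$. They depend only on $a[r_j]$ and on $a[r_{j+1}]$ respectively, and $Y_0$ is constant. Writing $(x'_j,t'_j)=\Theta(x_j,t_j)$, we have:
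\begin{enumerate}
\item[(i)] $t_j(a)(Y_j(b))=1$ if $d(a[r_j],b[r_j])\leq2\delta+2\kappa$;
\item[(ii)] $t'_j(a)(Y_{j+1}(b))>0$ if $d(a[r_{j+1}],b[r_{j+1}])\leq\rho$;
\item[(iii)] $x_{j+1}(a)$ lies in the smallest closed simplex of $E$ containing the point $z_j(a)=\ell_j(a)\cdot x'_j(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $z_j(a)$ is well defined as soon as (i) holds, by (\ref{support}) and Lemma \ref{step}(i). We use induction on $j$, and we also require $(x_j,t_j)$ to be $1/L$-Lipschitz on the sphere of radius $r_{j+1}$ about $o$. To start, let $Y_0$ be any even block, let $t_0$ be supported on $Y_0$, and let $x_0$ be a vertex of $E_{Y_0}$.

Suppose that $Y_j$ and $(x_j,t_j)$ are given and satisfy (i). In each piece that meets the sphere of radius $r_{j+1}$, choose a vertex $b$ on that sphere and a block $Y$ with $t'_j(b)(Y)=1$. Put $Y_{j+1}(a)=Y$ when $a[r_{j+1}]$ lies in this piece. Since $\Theta$ is uniformly continuous and $(\rho+\Delta)/L$ is small, (ii) holds.

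Let $r=r_{j+1}+2L$. Suppose that $|a|=|b|=r$ and $d(a,b)\leq\Delta+\delta$. Then $d(a[r_{j+1}],b[r_{j+1}])\leq\delta$. So the values of $(x_j,t_j)$ at $a$ and $b$ differ by at most $\delta/L$, and those of $\ell_j$ differ by at most $(\Delta+\delta)/L$. Let $\sigma$ consist of the blocks $Y$ for which $\ell_j(a)_Y$ or $\ell_j(b)_Y$ is nontrivial. They have weight at least $1/2$ in both $t_j(a)$ and $t_j(b)$, so $x'_j(a),x'_j(b)\in E_\sigma$. By uniform continuity,
\begin{equation}\label{close}
\|z_j(a)-z_j(b)\|<1 .
\end{equation}
The lower bounds on $L$ used for (ii) and (\ref{close}) do not depend on $j$.

In each piece that meets the sphere of radius $r$, choose a vertex $b$ on that sphere and a vertex of $E$ of weight $1$ in $z_j(b)$. Call the latter $v(a)$ when $a[r]$ lies in this piece. Let $\Omega_Y$ be the set of $a$, with $|a|\geq r_{j+1}$, such that $d(a[r_{j+1}],b[r_{j+1}])\leq2\delta+2\kappa$ for some $b$ with $Y_{j+1}(b)=Y$. For $|a|=r_{j+2}$ we define
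$$x_{j+1}(a)=\hat v(a),\qquad t_{j+1}(a)(Y)=\bigl(1-d(a,\Omega_Y)/L\bigr)_+ .$$
These are $1/L$-Lipschitz, and (i) holds for $j+1$.

For $a'\in B(a,L)$ we have $(a|a')\geq r$, so $d(a[r],a'[r])\leq\delta$. Hence $v$ takes at most $k+1$ values on this ball. By (\ref{close}) they all lie in $\supp z_j(a)$. This proves (iii), and shows that $x_{j+1}(a)\in E^{(k)}$.

In the same way, every $Y\in\supp t_{j+1}(a)$ equals $Y_{j+1}(b)$ for some $b$ with $d(a[r_{j+1}],b[r_{j+1}])\leq\rho$. There are at most $k+1$ such blocks. By (ii), each of them has $x'_j(a)\in E_Y$. By parity $\ell_j(a)_Y$ is trivial, so $z_j(a)\in E_Y$. As $E_Y$ is a subcomplex, it contains $x_{j+1}(a)$. Therefore $(x_{j+1}(a),t_{j+1}(a))\in\St_k$.
\end{proof}

Let $J(a)=\lfloor|a|/(3L)\rfloor$, and let $c_j(a)=\partial Y_j(a)$ for $0\leq j\leq J(a)$.

\begin{lemma}\label{geodesic}
The curves $c_0(a),\dots,c_{J(a)}(a)$ form a geodesic in $\C(\Sigma)$. Let $Y$ be a block with the parity of $j$ which is equal to or disjoint from $Y_j(a)$. Then $c_l(a)$ cuts each $V_i(Y)$, for $j+2\leq l\leq J(a)$.
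\end{lemma}

\begin{proof}
We omit $a$ from the notation. Consecutive blocks are disjoint, since $x'_j\in E_{Y_j}\cap E_{Y_{j+1}}$. For $0<j<J$, let $Z_j=Z_\tau$, where $\tau$ is given by Lemma \ref{step}(ii) for $(x_j,t_j)$. Then $c_j\subset\partial Z_j$. By parity, $c_{j-1}$ and $c_{j+1}$ cut $Z_j$, so consecutive domains $Z_j$ are transverse. The point $z_{j-1}$ lies on the face of $c_{j-1}$, and so does $x_j$ by Lemma \ref{construct}(iii). Hence
$$d_{Z_j}(c_{j-1},c_{j+1})\geq10M .$$

We now use the standard induction based on (P3), as in \cite{CLM}. We claim that for $l>j$ the curve $c_l$ cuts $Z_j$, and $d_{Z_j}(c_{j+1},c_l)\leq2M$. This is clear for $l=j+1$. For $l\geq j+2$, the claim for $j+1$ gives $d_{Z_{j+1}}(c_j,c_l)\geq8M$. So $c_l$ intersects $c_j$, and it cuts $Z_j$. By (P3), $d_{Z_j}(\partial Z_{j+1},c_l)\leq M$, which proves the claim. The symmetric statement holds for indices below $j$. Therefore
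\begin{equation}\label{angle}
d_{Z_j}(c_i,c_l)\geq6M\qquad\text{for } i<j<l .
\end{equation}

By (P2), a geodesic from $c_0$ to $c_J$ has an interior vertex $u_j$ that does not cut $Z_j$, for each $0<j<J$. The curve $u_j$ does not intersect $c_j$, and it lies in a block with the parity of $j$. So $u_j\neq u_{j+1}$. Suppose that $u_j=u_l$ with $l\geq j+2$. This curve cuts $Z_{j+1}$ and intersects neither $c_j$ nor $c_l$, which contradicts (\ref{angle}). Hence $d(c_0,c_J)=J$.

Finally, $\partial V_i(Y)$ cuts $Z_{j+1}$ and does not intersect $c_j$. By (\ref{angle}) it intersects $c_l$ for every $l\geq j+2$.
\end{proof}

Put $Y(a)=Y_{J(a)}(a)$ and $c(a)=\partial Y(a)$.

\begin{lemma}\label{distance}
If $a,b$ are adjacent, then the blocks $Y(a),Y(b)$ are equal or disjoint. For all vertices $a,b$,
$$\Bigl|\,d(c(a),c(b))-\frac{d(a,b)}{3L}\Bigr|\leq6 .$$
\end{lemma}

\begin{proof}
By Lemma \ref{construct}(ii), the blocks $Y_j(a),Y_j(b)$ are equal or disjoint whenever $d(a[r_j],b[r_j])\leq\rho$. This covers adjacent vertices with $J(a)=J(b)$. If $a,b$ are adjacent with $J(b)=j$ and $J(a)=j+1$, then $t_j(a)(Y(b))=1$ and $t'_j(a)(Y(a))>0$. So $x'_j(a)\in E_{Y(a)}\cap E_{Y(b)}$, and the blocks are disjoint.

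Now let $a,b$ be arbitrary. Put $j=\lfloor(a|b)/(3L)\rfloor$ and $s=J(a)+J(b)-2j$. Then $|s-d(a,b)/(3L)|\leq2$. So it is enough to show that
$$s-4\leq d(c(a),c(b))\leq s+1 .$$
The upper bound holds because $Y_j(a)$ and $Y_j(b)$ are equal or disjoint. If $J(a)$ or $J(b)$ is at most $j+1$, then $|J(a)-J(b)|\geq s-2$. In this case the lower bound follows from Lemma \ref{geodesic}, as $c_0(a)=c_0(b)$.

Assume that $J(a),J(b)\geq j+2$. Let $Y=Y_j(a)$ and $Q=Q_{j,Y}$. By (C3) there is an $i$ with $d(w^i_Q(a),w^i_Q(b))\geq5$. By (C2), passing from $a,b$ to $a^*,b^*$ moves each word by at most $1$. Smoothing moves each by at most $1$ again. So the $i$-th components of $\ell_j(a)_Y$ and $\ell_j(b)_Y$ are at distance at least $1$. By Lemma \ref{construct}(i), both $x'_j(a)$ and $x'_j(b)$ lie in $E_Y$. Thus $(**)$ applies to $V=V_i(Y)$, and gives
$$d_V(z_j(a),z_j(b))>2C_0+2C_1+3M .$$
By Lemma \ref{construct}(iii), we have $d_V(z_j(a),x_{j+1}(a))\leq C_0$. By Lemma \ref{geodesic}, all vertices of the geodesic $c_{j+2}(a),\dots,c(a)$ cut $V$. So $d_V(x_{j+1}(a),c_{j+2}(a))\leq C_1$ by Lemma \ref{step}(iii), and $d_V(c_{j+2}(a),c(a))\leq M$ by (P2). The same estimates hold for $b$. Therefore $d_V(c(a),c(b))>M$.

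By (P2), a geodesic from $c(a)$ to $c(b)$ has a vertex that does not intersect $\partial V$. This vertex is within $2$ of both $c_j(a)$ and $c_j(b)$. By Lemma \ref{geodesic}, the length of the geodesic is at least $(J(a)-j-2)+(J(b)-j-2)=s-4$.
\end{proof}

\begin{theorem}\label{planar}
Let $X$ be a connected hyperbolic graph of finite asymptotic dimension that has a coding. Let $\Sigma$ be a sphere with sufficiently many holes. Then there are $\epsilon>0$ and a map $\lambda$ from the vertices of $X$ to those of $\C(\Sigma)$ such that $|d(\lambda(a),\lambda(b))-\epsilon\,d(a,b)|\leq8$ for all $a,b$. If $X$ is countable and has finite chromatic number, then $\lambda$ can be chosen injective and edge preserving.
\end{theorem}

\begin{proof}
The first statement is Lemma \ref{distance}, with $\epsilon=1/(3L)$. For the second, enlarge $m$ at the outset so that $X$ has a proper coloring $\chi$ by $1,\dots,m$. Let $\lambda(a)$ be a curve around two of the three punctures in $V_{\chi(a)}(Y(a))$. There are infinitely many such curves, so by choosing them one at a time we can make $\lambda$ injective. If $a,b$ are adjacent, then $\lambda(a)$ and $\lambda(b)$ lie in disjoint blocks, or in disjoint disks of one block. So they are adjacent. Finally $d(\lambda(a),c(a))=1$, and the estimate follows from Lemma \ref{distance}.
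\end{proof}

\section{Edge Preserving Maps into $\C(\Sigma)$ when $\Sigma$ has arbitrary genus}

In this last section $\Sigma$ has genus $g$ and $n$ boundary components.

\begin{lemma}\label{cover}
Let $\Sigma_0$ be the sphere with $2g+2+\lfloor n/2\rfloor$ holes, and suppose that $\xi(\Sigma_0)\geq2$. There is an injective, edge preserving, quasi-isometric embedding $\C(\Sigma_0)\to\C(\Sigma)$.
\end{lemma}

\begin{proof}
Regard boundary components as punctures. The closed surface of genus $g$ has an involution with $2g+2$ fixed points whose quotient is a sphere. Place the punctures in pairs exchanged by the involution, with one at a fixed point if $n$ is odd. Then $\Sigma$ covers an orbifold whose curve graph is $\C(\Sigma_0)$. Send each curve to one component of its preimage. Distinct curves go to distinct curves, and disjoint curves go to disjoint curves. By Rafi-Schleimer \cite[Theorem 7.1]{RS}, taking preimages under an orbifold cover is a quasi-isometric embedding of curve graphs.
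\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
The graph $\C(R)$ is countable, connected and hyperbolic \cite{MM1}, and it has finite asymptotic dimension \cite{BF}. It has finite chromatic number by Lemma \ref{group}, and a coding by Theorem \ref{coding}. A connected hyperbolic graph of bounded degree is countable and has finite chromatic number. It has finite asymptotic dimension by \cite{Ro}, and a coding by Lemma \ref{bounded}. In both cases Theorem \ref{planar} gives the result when $\Sigma$ has genus zero. The general case follows by composing with the map of Lemma \ref{cover}, since $\xi(\Sigma_0)$ tends to infinity with $\xi(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Theorem \ref{planar} and Lemma \ref{cover} show that (iii) implies (ii), and (ii) clearly implies (i). Suppose that $f:X\to\C(R)$ is a quasi-isometric embedding. Then $X$ is hyperbolic and has finite asymptotic dimension. Take a coding of $\C(R)$ based at $f(o)$. For a set $Q$ of vertices of $X$, let $Q'$ be the $r$-neighborhood of $f(Q)$. By the stability of quasigeodesics, $f$ takes geodesics and centers of triangles to within a bounded distance of geodesics and centers of triangles. So if we choose $r$ large, and then $\kappa$ large, the maps $w^i_{Q'}\circ f$ satisfy (C1)--(C3). Hence (i) implies (iii).
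\end{proof}

\end{document}
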